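\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{mathtools,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\ep}{\varepsilon}
\newcommand{\hook}{\mathbin{\lrcorner}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
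\DeclarePairedDelimiter{\av}{\langle}{\rangle}

\begin{document}

\title{Toric \(G_2\)-cones with prescribed multi-moment graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the multi-moment graphs of \(G_2\)-cones over compact nearly K\"ahler six-manifolds with \(T^3\)-symmetry. A finite set of rational rays in \(\bR^3\) occurs if and only if it is not planar and has zero tension. The structures are obtained by solving a Minkowski problem for a singular real Monge-Amp\`ere equation.
\end{abstract}

\maketitle

\section{Introduction}

Torus symmetry often reduces existence questions in geometry to combinatorics. For Calabi-Yau cones this was achieved by Futaki, Ono and Wang \cite{FOW}, who showed that every good toric diagram is realised by a Sasaki-Einstein manifold. For \(G_2\)-manifolds with a multi-Hamiltonian action of \(T^3\), the combinatorial object is the graph of Madsen and Swann \cite{MS}, which is the image of the special orbits under the multi-moment map. Dixon, Madsen and Swann \cite{DMS} compute these graphs for the circle bundles of Foscolo, Haskins and Nordstr\"om \cite{FHN1}. The opposite problem is to produce a geometry from a given graph. We solve it for cones.

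The link of a \(G_2\)-cone is a nearly K\"ahler six-manifold \cite{Bar}, and compact examples are scarce. The simply connected ones in the literature are the four homogeneous spaces, see Butruille \cite{But}, and the two structures of Foscolo and Haskins \cite{FH} on \(S^6\) and \(S^3\times S^3\). With \(T^3\)-symmetry, Moroianu and Nagy \cite{MN} reduced the local problem to one equation of Monge-Amp\`ere type, and Dixon \cite{Dix} described the global shape that a compact solution must have. The homogeneous \(S^3\times S^3\) and its quotients have remained the only compact solutions, cf.\ Russo and Swann \cite{RS}.

\begin{theorem}\label{thm:main}
Let \(\U_1,\dots,\U_n\in\bZ^3\) be distinct primitive vectors. The rays \(\bR_{>0}\U_a\) form the multi-moment graph of the \(G_2\)-cone over a compact toric nearly K\"ahler six-manifold if and only if the \(\U_a\) span \(\bR^3\) and
\[
\U_1+\dots+\U_n=0.
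\]
\end{theorem}

There is no assumption of genericity, or of closeness to a known or collapsed solution. We do not address uniqueness.

The conditions are those of Minkowski's theorem on polytopes with prescribed facets, and the proof belongs to convex geometry. In Sections \ref{sec:cones} and~\ref{sec:convex} we associate to a convex body in \(\bR^3\) the solution of a singular Dirichlet problem. The graph then appears as a measure on \(S^2\), given by a high order term in the boundary expansion of that solution. We prescribe a finite difference version of this term by a degree argument in Section~\ref{sec:approx}, and pass to the limit in Section~\ref{sec:estimates}. The main estimate combines a pointwise differential inequality, Proposition~\ref{prop:super}, with the Alexandrov-Fenchel inequality. Smoothness of the six-manifold is proved in Section~\ref{sec:smooth}. Section~\ref{sec:examples} contains examples, which realise every value of the second Betti number.

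\section{Toric \(G_2\)-cones}\label{sec:cones}

A connected six-manifold \(M\) is \emph{nearly K\"ahler} if its cone \(\bR_{>0}\times M\) carries a torsion-free \(G_2\)-structure \(\varphi\) that is homogeneous of degree three. It is \emph{toric} if \(T^3=\bR^3/\bZ^3\) acts effectively on \(M\) preserving \(\varphi\). As \(\varphi\) and \({*}\varphi\) have invariant primitives, there is then a multi-moment map \((\nu,\mu)\) with values in \(\bR^3\times\bR\). It takes the radial field to
\[
E=3\nu\cdot\partial_\nu+4\mu\,\partial_\mu .
\]
We write \(\Sigma\cong S^3\) for the space of orbits of \(E\) in \(\bR^4\setminus\{0\}\).

We need the following facts from \cite[Sections 3 and 4]{MS}. The map \((\nu,\mu)\) induces a local homeomorphism of the orbit space to \(\bR^4\). The special orbits map to a trivalent graph. Along an edge, \(\mu\) is constant and \(\nu\) moves in the direction of the generator of the stabiliser. Where the action is free,
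\begin{equation}\label{eq:ansatz}
\begin{gathered}
\varphi=-\det(V)\,d\nu_{123}+d\mu\wedge d\nu^T\adj(V)\theta+\sum_{(ijk)=(123)}\theta_{ij}\wedge d\nu_k,\\
g=\theta^TV^{-1}\theta+d\nu^T\adj(V)\,d\nu+\det(V)\,d\mu^2,
\end{gathered}
\end{equation}
for a connection \(\theta\) and a positive definite matrix \(V(\nu,\mu)\). Conversely, \eqref{eq:ansatz} is torsion-free if \(\Div V=0\) and \(d\theta=\Theta\), where
\begin{equation}\label{eq:curv}
\Theta_\ell=\sum_i\bigl(\curl(\adj(V)e_i)\bigr)_\ell\,d\nu_i\wedge d\mu+(V_\mu e_\ell)\hook d\nu_{123}.
\end{equation}
Here \(\Div\) and \(\curl\) refer to the variables \(\nu\).

The necessity of the conditions in Theorem~\ref{thm:main} follows quickly, cf.\ \cite{Dix}. A local homeomorphism cannot map a ray to the origin, so we get a local homeomorphism \(M/T^3\to\Sigma\). For compact \(M\) this is a homeomorphism. The graph is invariant under \(E\), so it consists of distinct rays \(\bR_{>0}\U_a\) in \(\mu=0\). By the flat model \(T^2\times\bR\times\bC^2\) for an edge, the Chern class of the free part takes the value \(\U_a\) on a small sphere around the \(a\)th point of \(\Sigma\), up to a sign independent of \(a\). Thus \(\sum\U_a=0\). The special orbits have codimension four, so the homotopy sequence of the free part gives
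\begin{equation}\label{eq:homotopy}
0\to\pi_2(M)\to\bZ^n/\bZ(1,\dots,1)\xrightarrow{(\U_a)}\bZ^3\to\pi_1(M)\to0.
\end{equation}
As \(M\) is Einstein with positive scalar curvature, \(\pi_1(M)\) is finite. Hence the \(\U_a\) span \(\bR^3\).

Our cones will come from positive functions \(q(y)\), \(y\in\bR^3\), that satisfy
\begin{equation}\label{eq:q}
\det W=\frac3{8q},\qquad W=-D^2q+\frac{3}{8q}\,dq\otimes dq.
\end{equation}
This is a Legendre transform of the equation in \cite{MN}.

\begin{proposition}\label{prop:cone}
Suppose \(q\) satisfies \eqref{eq:q} and \(D^2q<0\). For \(r>0\), put
\begin{equation}\label{eq:coords}
\nu=-\tfrac13r^3\nabla q,\qquad\mu=\pm r^4\sqrt{q/6},\qquad V=-r^{-2}D^2q.
\end{equation}
Then \((\nu,\mu)\) are local coordinates, \(\Div V=0\), \(d\Theta=0\) and \(E\hook\Theta=0\). The horizontal lift of \(E\) has \(g(E,\cdot)=r\,dr\).
\end{proposition}

\begin{proof}
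Put \(\tau=\mu^2/2=r^8q/12\). For fixed \(\tau\) we have \(d\nu=\frac13r^3W\,dy\), so \((\nu,\tau)\) are coordinates. In the rest of the proof \(\nabla\) and \(D^2\) refer to \(\nu\). Since
\[
d\bigl(y\cdot\nu+\tfrac8{15}r^3q\bigr)=y\cdot d\nu+\tfrac{12}5r^{-5}d\tau,
\]
the matrix \(N=\partial y/\partial\nu=3r^{-3}W^{-1}\) is a Hessian, and \(N_\tau=\frac{12}5D^2(r^{-5})\). The definitions give
\[
\det N=864\,\tau r^{-17},\qquad\nabla r=\frac{r^6N\nu}{32\tau},\qquad V=3r^{-5}N^{-1}-\frac{9\,\nu\nu^T}{32\tau}.
\]
As \(\adj N\) is divergence-free, both terms of \(V\) have divergence \(9\nu/(8\tau)\), and \(\Div V=0\).

Using \(3\nu\cdot\nabla r+8\tau r_\tau=r\) in the formulae for a rank one perturbation, we find \(\det V=rr_\tau/4\) and
\[
\adj V=\tfrac1{12}r^6r_\tau N+\nabla r\otimes\nabla r=\tfrac1{84}(r^7N)_\tau+\tfrac1{14}D^2(r^2).
\]
Thus \(3\adj(V)\nu=r\nabla r\) and \(4\mu\det V=rr_\mu\), which is the last assertion. For a constant vector \(e\), we have \(\curl(r^7Ne)=7r^6\nabla r\times Ne=63\,V(\nu\times e)\). So \(\curl(\adj(V)e)=\frac34V_\tau(\nu\times e)\), and \eqref{eq:curv} becomes
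\[
\Theta_\ell=\tfrac14E\hook\bigl((V_\tau e_\ell)\hook d\nu_{123}\wedge d\mu\bigr).
\]
The three-form in brackets is closed and \(E\)-invariant, so \(d\Theta=0\).
\end{proof}

\section{Convex bodies}\label{sec:convex}

\subsection{The Dirichlet problem}

For \(w=-q^{5/8}\), equation \eqref{eq:q} reads
\[
\det D^2w=c_0\abs w^{-17/5},\qquad c_0=\tfrac38\bigl(\tfrac58\bigr)^3.
\]
On any bounded convex domain \(\Omega\subset\bR^3\) this has a unique convex solution in \(C^\infty(\Omega)\cap C(\overline\Omega)\) with zero boundary values, see Cheng and Yau \cite{CY} and Le \cite{Le}. From now on \(q\) denotes the corresponding function. If \(A\) is affine, then \(\abs{\det A}^{-1/2}q\circ A\) is the solution on \(A^{-1}\Omega\). By the comparison principle, \(q\) increases with \(\Omega\), and so depends continuously on it.

\begin{lemma}\label{lem:interior}
Let \(y_0\in\Omega\) and \(t=q(y_0)\). There is an affine map \(A\), with \(A(0)=y_0\) and \(\det A=t^2\), such that \(\hat q=t^{-1}q\circ A\) satisfies
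\[
\tfrac12\leqslant\hat q\leqslant2,\qquad\abs{D^j\hat q}\leqslant C_j,\qquad D^2(-\hat q^{5/8})\geqslant c
\]
on the ball \(B_c\). The constants are absolute.
\end{lemma}

\begin{proof}
Normalise so that \(y_0=0\) and \(B_1\subset\Omega\cap-\Omega\subset B_{\sqrt3}\). The polar body then contains vectors \(\xi_1,\xi_2,\xi_3\) whose determinant is bounded below. A bounded multiple of \(-\prod(1-\xi_i\cdot y)^{5/16}\) solves the equation on a simplicial cone containing \(\Omega\). This bounds \(\abs w\) above on bounded sets. Replacing one face by a given supporting plane shows also that \(w\to0\) at the boundary, locally uniformly in \(\Omega\). Comparison with a ball of radius \(d\) in \(\Omega\) gives \(\abs w\geqslant cd^{15/16}\) at its centre.

Any sequence of normalised solutions thus subconverges to an Alexandrov solution on a convex domain without lines. The limit is not affine on any segment from an interior point to the boundary, because of the exponent \(15/16\). By Caffarelli \cite{Ca1}, a non-trivial contact set with a supporting plane has no interior extreme point. Hence the limit is strictly convex. The \(C^{2,\beta}\) estimate of \cite{Ca2} and Schauder theory now give uniform bounds near \(0\), and a bounded dilation arranges \(\det A=t^2\).
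\end{proof}

\subsection{Level sets}

Extend functions of \(\omega\in S^2\) to be homogeneous of degree one. For such a function \(a\), let \(D^2a\) be its Hessian on \(\omega^\perp\), and put
\[
[a,b]=\tfrac12\tr\bigl(\adj(D^2a)D^2b\bigr)=\tfrac12\Div_{S^2}\bigl(\adj(D^2a)\nabla_{S^2}b\bigr)+[a,1]\,b.
\]
Integrals without a stated domain are over \(S^2\). The expression \(\int a[b,c]\) is totally symmetric. If \(h\) and \(a\) are support functions and \(D^2h>0\), then every \(C^2\) function \(\eta\) satisfies
\begin{equation}\label{eq:AF}
[h,\eta]^2\geqslant[h,h][\eta,\eta],\qquad\Bigl(\int\eta[h,a]\Bigr)^2\geqslant\int\eta[h,\eta]\int a[h,a].
\end{equation}
The second of these is the Alexandrov-Fenchel inequality, see Schneider \cite{Sch}.

For \(0\leqslant t<t_{\max}=\max q\), let \(h(\cdot,t)\) be the support function of \(\{q\geqslant t\}\). Define
\[
L=-\partial_th,\quad X=L^{-4},\quad Y=-\partial_tX,\quad S=[h,h],\quad f=Y/S.
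\]
At the point \(y=\nabla h\), we have \(\nabla q=-\omega/L\) and \(f=4\det(-D^2q)\). Also \(dy=LS\,d\omega\,dt\). Thus \(q\) is concave exactly when \(Y\geqslant0\). For any function \(q\) with strictly convex level sets, \(\frac83q\det W=(X+\frac23tY)/S\). So \eqref{eq:q} is
\begin{equation}\label{eq:S}
S=X+\tfrac23tY.
\end{equation}
We will mostly use the variable \(\ep=\sqrt t\), and a prime will denote \(d/d\ep\). We have \(h_\ep=-2\ep L\) and \(L_\ep=\frac12\ep L^5Y\). Differentiating \eqref{eq:S} twice gives
\begin{gather}
6[h,L]=Y-\ep Y_\ep,\label{eq:hL}\\
Y_{\ep\ep}+3[h,L^5Y]=12[L,L].\label{eq:Y}
\end{gather}

The following is our Minkowski problem. It prescribes \(-Y_\ep\) at \(\ep=0\).

\begin{theorem}\label{thm:mink}
Let \(\sigma\) be a finite positive measure on \(S^2\), not supported on a great circle, with \(\int\omega\,d\sigma=0\). Then there is a bounded convex domain with \(Y\geqslant0\) for which the even extensions of \(h,L,Y\) to some cylinder \(S^2\times(-\ep_*,\ep_*)\) satisfy
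\[
h\in C^{2,\beta},\quad D^2h>0,\quad 0<L\in C^\beta\cap W^{2,12/7},\quad Y\in L^2
\]
for some \(\beta>0\) and, as distributions,
\begin{equation}\label{eq:weak}
Y_{\ep\ep}+3[h,L^5Y]=12[L,L]-2\sigma\otimes\delta_{\ep=0}.
\end{equation}
\end{theorem}

The proof ends in Section~\ref{sec:estimates}. We begin with the boundary values for smooth domains, using approximate solutions in the manner of Fefferman \cite{Fe}. Subscripts \(0\) and \(\delta\) will indicate values at \(t=0\) and \(t=\delta\).

\begin{lemma}\label{lem:boundary}
Let \(h_0\) range over a bounded subset of \(C^{10}\) on which \(D^2h_0\geqslant c>0\). As \(t\to0\), the functions \(X\) and \(Y\) converge to
\[
X_0=[h_0,h_0]\qquad\text{and}\qquad Y_0=6[h_0,L_0],\quad\text{where } L_0=X_0^{-1/4},
\]
uniformly in \(\omega\) and \(h_0\).
\end{lemma}

\begin{proof}
The family \(\tilde h=h_0-tL_0-\frac18t^2L_0^5Y_0\) satisfies \eqref{eq:S} up to \(O(t^2)\). It defines functions \(\tilde q\) and \(\tilde w\) near \(\partial\Omega\). Let \(\ell\geqslant0\) be the distance to a tangent plane of \(\Omega\). Given \(\kappa>0\), the comparison principle on a small cap \(\{\ell<\ell_0\}\) gives
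\[
w\geqslant(1+\kappa)\tilde w-C\ell,\qquad\tilde w\geqslant(1+\kappa)w-C\ell
\]
for large \(C\). Along the normal, \(\abs{\tilde w}\) is comparable to \(\ell^{5/8}\). So \(w/\tilde w\to1\) at the boundary, that is, \(h-\tilde h=o(t)\).

Adding \(\pm At^{9/4}\) to \(\tilde h\) changes \(X+\frac23tY-S\) by
\[
\pm\tfrac32AL_0^{-5}t^{5/4}\bigl(1+O(t)+O(At^{5/4})\bigr).
\]
Take \(A=\kappa t_1^{-5/4}\), with first \(\kappa\) and then \(t_1\) small. The two families are then barriers on \([0,t_1]\), and they enclose \(h\) at \(t_1\). Hence \(q-\tilde q=O(t^{9/4})\).

In the coordinates of Lemma~\ref{lem:interior}, the rescaled difference is \(O(t^{5/4})\) and solves a uniformly elliptic linear equation with right-hand side \(O(t^2)\). It is therefore \(O(t^{5/4})\) in \(C^2\). This gives \(X-\tilde X=o(1)\) and \(tf-t\tilde f=O(t^{5/4})\), and the result follows from \eqref{eq:S}.
\end{proof}

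Affine covariance gives conservation laws. For an affine vector field \(Z(y)=Qy+b\), put \(\eta_Z=\omega\cdot Z(\nabla h)\), which is the variation of \(h\) under the flow of \(Z\). Define functions of \(\ep\) by
\[
\alpha=\int L^{-3},\qquad I=\int LY,\qquad v=\int_\ep^{\sqrt{t_{\max}}}I\,d\ep=\int_{\{q>\ep^2\}}\frac{f\,dy}{2\sqrt q}.
\]
Note that \(\alpha'=-\frac32\ep I\).

\begin{lemma}\label{lem:noether}
On each level, \(\int\eta_ZY=(2\alpha-\ep v)\Div Z\).
\end{lemma}

\begin{proof}
If \(\Div Z=0\), then the flow preserves volumes and \(\int L^{-3}\). So \(\int\eta_ZS=0\) and \(\int X\partial_t\eta_Z=0\). By \eqref{eq:S}, \(p=\int\eta_ZX\) satisfies \(p=\frac23t\,\partial_tp\). It tends to zero at \(t_{\max}\), so it vanishes, and so does \(\int\eta_ZY=-\partial_tp\).

For \(Z(y)=y\), we have \(\eta_Z=h\). By \eqref{eq:hL} and \eqref{eq:S}, \(j=\int hY\) satisfies \(j-\ep j'=6\alpha+6\ep^2I\). The function \(6\alpha-3\ep v\) solves the same equation, and both tend to zero at \(t_{\max}\).
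\end{proof}

\subsection{A differential inequality}

Consider the operator and quadratic form
\begin{gather*}
\cD\psi=(L^{-3}\psi_\ep)_\ep+3L[h,L\psi]-3L[h,L]\psi,\\
\Gamma(\psi)=L^{-3}\psi_\ep^2+\tfrac32L^2\adj(D^2h)(\nabla_{S^2}\psi,\nabla_{S^2}\psi).
\end{gather*}
Then \(\cD\) is the divergence form operator associated to \(\Gamma\) and \(d\omega\,d\ep\).

\begin{proposition}\label{prop:super}
If \(Y\geqslant0\), then for \(0<t<t_{\max}\) we have \(Y>0\) and
\begin{equation}\label{eq:super}
\cD f\leqslant\tfrac34LYf.
\end{equation}
\end{proposition}

\begin{proof}
Work first where \(Y>0\). Put
\[
F=Y/X,\qquad e=\ep^2F,\qquad\gamma=\ep F_\ep/F,\qquad k=X/S=3/(3+2e).
\]
Since \(X_\ep=-2\ep FX\), we have
\[
6[h,L]=Y(1-\gamma+2e),\qquad Y_{\ep\ep}=X\bigl(F_{\ep\ep}-F^2(2+6\gamma-4e)\bigr).
\]
Equation \eqref{eq:Y} and the first inequality of \eqref{eq:AF} give
\[
\frac{L^3\cD F}{F^2}=\tfrac32+5\gamma-5e+\frac{12[L,L]}{XF^2}\leqslant\tfrac32+5\gamma-5e+\tfrac13k(1-\gamma+2e)^2.
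\]
From \(1/f=1/F+\frac23\ep^2\), we get
\[
\frac{\cD f}{f^2}=\frac{\cD F}{F^2}-\frac{2\Gamma(F)}{F^3}-\tfrac23\cD(\ep^2)+2f\,\Gamma(1/f).
\]
The derivatives along \(S^2\) in the two \(\Gamma\)-terms make a non-positive contribution, because \(f\leqslant F\). As \(L^3\cD(\ep^2)=2-3e\), we obtain
\begin{align*}
\frac{L^3\cD f}{f^2}&\leqslant\tfrac16+5\gamma-3e+\tfrac13k(1-\gamma+2e)^2-\frac{2\gamma^2}e+\frac{2k}e\bigl(\gamma-\tfrac43e\bigr)^2\\
&=\frac3{4k}-k\bigl(\gamma-e+\tfrac12\bigr)^2.
\end{align*}
This gives \eqref{eq:super}. Finally, \(f>0\) near the maximum of \(q\). If \(f\) had a zero, then Hopf's lemma, applied on a ball in \(\{f>0\}\) touching the zero set, would contradict \(f\geqslant0\).
\end{proof}

Let \(\cK_R\) be the set of domains with \(R^{-1}\leqslant h_0\leqslant R\) and \(Y\geqslant0\). It is compact in the Hausdorff topology. Fix \(t_*=\ep_*^2\) with \(2t_*<t_{\max}\) throughout \(\cK_R\). On compact subintervals of \((0,t_*]\), all the functions above are then uniformly smooth, and \(L\), \(Y\) and \(D^2h\) are uniformly positive.

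\begin{lemma}\label{lem:basic}
On \(\cK_R\), for \(0<\ep\leqslant\ep_*\), we have \(L\leqslant C\), \(I\leqslant C\) and \(c\leqslant\alpha,v\leqslant C\).
\end{lemma}

\begin{proof}
The function \(L\) increases with \(\ep\), so \(L\leqslant C\) and \(c\leqslant\alpha\leqslant\int LS\leqslant C\). By \eqref{eq:hL},
\begin{equation}\label{eq:I}
6\int L[h,L]=I-\ep I'+2\int L^{-5}L_\ep^2.
\end{equation}
The left-hand side is at most \(6(\int LS)^2/\int hS\leqslant C\), by \eqref{eq:AF}. So \((I/\ep)'\geqslant-C/\ep^2\), and integration from \(\ep\) to \(\ep_*\) gives \(I\leqslant C\). The bounds on \(v\) follow.
\end{proof}

\section{An approximate boundary condition}\label{sec:approx}

Fix \(\sigma\) as in Theorem~\ref{thm:mink}. For small \(\delta=\ep_0^2\), convolution gives smooth densities \(0\leqslant\sigma_\delta\leqslant1/\delta\) with \(\int\omega\sigma_\delta=0\) that converge weakly to \(\sigma\). We will replace \(-Y_\ep\) by \((Y_0-Y_\delta)/\ep_0\). The point is that \(Y_0\) is a fourth order differential expression in \(h_0\), whereas \(h_0\mapsto Y_\delta\) is smoothing. To control the affine position of \(\Omega\) we add a finite-dimensional correction, which will disappear in the limit.

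In this section we write \(h,L\) for \(h_0,L_0\), and \(\av{\cdot}\) for averages over \(S^2\). For \(s\in[0,1]\), let \(Q_s\) be the trace-free part of the symmetric matrix
\[
\tfrac12\int(\nabla h\otimes\omega+\omega\otimes\nabla h)\,(s\sigma_\delta+1-s).
\]
For a constant \(\Lambda\geqslant1\), put
\[
Z(y)=\Lambda\bigl(Q_sy+\log\av h\,y+\av{h\omega}\bigr),\qquad\zeta=\eta_Z/h,\qquad\lambda=\frac{3v(\ep_0)}{\int h\sigma_\delta}.
\]
The trace of the above matrix is at least a constant times the diameter of \(\Omega\). Its value on a unit vector is at most a constant times the width in that direction. Moreover, \(3\av{h\omega}\) is the Steiner point, which is interior to \(\Omega\). So there are \(R\) and \(c_1>0\), independent of \(\delta\), \(s\) and \(\Lambda\), such that
\begin{equation}\label{eq:position}
\abs Z\leqslant c_1\Lambda\quad\text{implies}\quad 2/R\leqslant h\leqslant R/2.
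\end{equation}
We fix this \(R\). On \(\cK_R\) we have \(c\leqslant\lambda\leqslant C\).

\begin{lemma}\label{lem:Z}
There is a \(c_2>0\) with the following property. Suppose \(R^{-1}\leqslant h\leqslant R\), and that \(Z\) is any affine field with symmetric linear part and \(\Div Z\geqslant-c_2\abs Z\). Then \(\int\chi^2\eta_Z/h\geqslant c_2\abs Z\) for some \(\chi\) with \(\norm\chi_{C^1}\leqslant1\).
\end{lemma}

\begin{proof}
Otherwise a limit gives a convex body and a field with \(\abs Z=1\), \(\Div Z\geqslant0\) and \(\eta_Z\leqslant0\) almost everywhere. Each face of the body is the convex hull of limits of \(\nabla h\). So \(\omega\cdot Z(y)\leqslant0\) whenever \(\omega\) is an outward normal at \(y\), and the flow of \(Z\) maps the body into itself. As the flow does not decrease volume, it preserves the body. For symmetric linear part this forces \(Z=0\).
\end{proof}

\begin{proposition}\label{prop:approx}
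For each small \(\delta\), there is a \(\Lambda\) and a smooth domain in \(\cK_R\), with \(D^2h>0\), that solves
\begin{equation}\label{eq:approx}
Y_0=e^\zeta\bigl(sY_\delta+6(1-s)\bigr)+s\ep_0\lambda\sigma_\delta
\end{equation}
for \(s=1\).
\end{proposition}

\begin{proof}
We first estimate solutions in \(\cK_R\), for any \(s\). Constants \(C_\delta\) may depend on \(\delta\), but not on \(\Lambda\). The bracket in \eqref{eq:approx} lies between \(1/C_\delta\) and \(C_\delta\). As \(\int hY_0=6\alpha(0)\), we get \(\int e^\zeta\leqslant C_\delta\). Multiplying \eqref{eq:approx} by \(\eta_Z\), and using Lemma~\ref{lem:noether} and \(\zeta e^\zeta\geqslant-1\), gives
\[
\Div Z\geqslant-C\ep_0\abs Z-C_\delta.
\]
For small \(\delta\), Lemma~\ref{lem:Z} now implies \(\abs Z\leqslant C_\delta\). We choose \(\Lambda\) so large that \eqref{eq:position} applies.

Thus \(Y_0=6[h,L]\) is bounded. At a minimum of \(L/h\) we have \([h,L]\geqslant L^{-3}/h\), so \(L\) is bounded below as well as above. In an affine chart, \(h\) is a convex function of two variables whose Hessian determinant is pinched, so it is strictly convex with a uniform modulus. The function \(L\) solves the linearised Monge-Amp\`ere equation with bounded right-hand side. Hence \(L\) is bounded in some \(C^\beta\), by Caffarelli and Guti\'errez \cite{CG}, see also \cite{TW2}. Then \(h\) is bounded in \(C^{2,\beta}\), by \cite{Ca2}. Schauder estimates bound all higher derivatives.

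Let \(\cO\subset C^{10,1/2}(S^2)\) be defined by
\[
R^{-1}<h<R,\qquad\norm h<K,\qquad D^2h>1/K,\qquad\min_{\overline\Omega}f>0.
\]
It is open, by Lemma~\ref{lem:boundary}. A solution in \(\overline\cO\) has \(Y>0\) for \(t>0\), by Proposition~\ref{prop:super}, and then \(Y_0>0\), by \eqref{eq:approx}. So for large \(K\) there are no solutions on \(\partial\cO\).

The expression \(Y_0\) is quasilinear and elliptic in \(h\), with the symbol of \(-3L^5[h,[h,\cdot]]\). Let \(P_h\) be its fourth order part, whose coefficients involve two derivatives of \(h\), minus a large constant. Then \(P_h\) is invertible for \(h\in\overline\cO\), by G\aa rding's inequality. Equation \eqref{eq:approx} takes the form \(h=P_h^{-1}B_s(h)\), where \(B_s\) is continuous and bounded with values in \(C^{7,1/2}\). The right-hand side is bounded in \(C^{11,1/2}\). So the Leray-Schauder degree on \(\cO\) is defined and independent of \(s\).

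It remains to consider \(s=0\), where the equation is \([h,L]=e^\zeta\). Write \(\zeta=\Lambda\log\av h+\eta/h\), so that \(\eta\) comes from the divergence-free part of \(Z\). Lemma~\ref{lem:noether} gives \(\int\eta e^{\eta/h}=0\), and so
\[
\int\eta(e^{\eta/h}-1)=-\int\eta=-\Lambda\abs{Q_0}^2.
\]
Hence \(\eta=0\), \(Q_0=0\) and \(\av{h\omega}=0\), and \([h,L]\) is the constant \(\kappa=\av h^\Lambda\). By \eqref{eq:AF}, we have \(\kappa\geqslant\av L\av h\) and \(\av h^2\geqslant\av{L^{-4}}\). Therefore
\[
\av{L^{-3}}=\av{h[h,L]}=\kappa\av h\geqslant\av L\av{L^{-4}}.
\]
By Chebyshev's inequality \(L\) is constant. So \(\Omega\) is a ball centred at \(0\), and \(\av h^{1/2}=\av h^\Lambda\) shows that \(h=1\).

The unit ball lies in \(\cO\), since \eqref{eq:hL} gives \((Y/\ep)_\ep<0\) for radial solutions and \(Y\) vanishes at \(t_{\max}\). On spherical harmonics of degree \(l\), the linearisation of \([h,L]\) at \(h=1\) is \(b-b^2/2\), where \(b=1-l(l+1)/2\). That of \(\zeta\) is \(\Lambda\) for \(l=0\), is positive for \(l=1,2\), and is zero otherwise. The difference is always negative, so the degree is \(\pm1\).
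\end{proof}

\section{Uniform estimates}\label{sec:estimates}

We now study the solutions of
\begin{equation}\label{eq:jump}
Y_0=e^\zeta Y_\delta+\ep_0\lambda\sigma_\delta
\end{equation}
given by Proposition~\ref{prop:approx}. All constants are independent of \(\delta\).

\begin{lemma}\label{lem:Zsmall}
We have \(\abs Z\leqslant C\ep_0\).
\end{lemma}

\begin{proof}
Let \(\norm\chi_{C^1(S^2)}\leqslant1\) and put \(\psi=\chi L^{3/2}\). Multiplying \(\cD\log f\leqslant\frac34LY-\Gamma(\log f)\) by \(\psi^2\) and completing the square gives
\[
\Bigl(\int\chi^2\log f\Bigr)''\leqslant\tfrac34\int\psi^2LY+\int\Gamma(\psi)\leqslant C+C\int L^{-2}\Gamma(L).
\]
By \eqref{eq:I}, \(\int L^{-2}\Gamma(L)=3\int L^2[h,1]-\frac12(I-\ep I')\), and this has bounded integral over \((0,\ep_*)\). Thus \((\int\chi^2\log f)'\geqslant-C\). Since \(\int\log(X_0/X_\delta)\leqslant C\delta\) and \(S_\delta\geqslant X_\delta\), we conclude that
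\[
\int\chi^2\zeta\leqslant\int\chi^2\log(Y_0/Y_\delta)\leqslant C\ep_0.
\]

On the other hand, Lemma~\ref{lem:noether} shows that \(\int h_0Y_0\geqslant\int h_\delta Y_\delta\). As \(h_0-h_\delta\leqslant\delta L_\delta\), we get \(\int h_0(Y_0-Y_\delta)\geqslant-C\delta\). Using \eqref{eq:jump} and \(\zeta e^\zeta\geqslant e^\zeta-1\), we find
\[
2\alpha(0)\Div Z=\int h_0\zeta Y_0\geqslant-C\ep_0(1+\abs Z).
\]
The result follows from Lemma~\ref{lem:Z}.
\end{proof}

\begin{proposition}\label{prop:energy}
With \(\vartheta=\min(\ep/\ep_0,1)\), we have
\[
\int_0^{\ep_*}\vartheta\int\bigl(LYf^{2/3}+\Gamma(f^{1/3})\bigr)\,d\ep\leqslant C.
\]
\end{proposition}

\begin{proof}
Put \(\psi=f^{1/3}\), \(\Phi=\int L^{-3}\psi^2\), \(P=\int LY\psi^2\) and \(G=\int\Gamma(\psi)\). By \eqref{eq:super}, \(\cD(\psi^2)\leqslant\frac12LY\psi^2-2\Gamma(\psi)\), so
\begin{equation}\label{eq:Phi}
\Phi''+\tfrac32(\ep P)'+2G\leqslant\tfrac12P.
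\end{equation}
For \(\eta=L\psi\), we have \(L^{-5}\eta_\ep^2=L^{-3}\psi_\ep^2+\frac12\ep Y(L\psi^2)_\ep\). Together with \eqref{eq:hL}, this gives
\[
G=\int L^{-5}\eta_\ep^2-3\int\eta[h,\eta]+P-\tfrac12(\ep P)'.
\]
H\"older's inequality gives \(\int\eta S\leqslant I^{1/3}(\int LS)^{2/3}\leqslant C\), so \(\int\eta[h,\eta]\leqslant C\), by \eqref{eq:AF}. Substituting in \eqref{eq:Phi}, we get
\[
\Phi''+\tfrac12(\ep P)'+\tfrac32P\leqslant C.
\]
Multiply by \(\vartheta\) and integrate by parts. For each \(\delta\), the functions \(\Phi\) and \(P\) are continuous at \(0\), and \(\ep\Phi'\to0\) along a sequence. Since \(\ep\vartheta'\leqslant\vartheta\), we obtain
\[
\frac{\Phi(0)-\Phi(\ep_0)}{\ep_0}+\int_0^{\ep_*}\vartheta P\,d\ep\leqslant C.
\]
Now \(X_0\geqslant X_\delta\) and \(Y_0\geqslant(1-C\ep_0)Y_\delta\), by Lemma~\ref{lem:Zsmall}. So
\[
\Phi(0)=\int X_0^{1/12}Y_0^{2/3}\geqslant(1-C\ep_0)\int X_\delta^{1/12}Y_\delta^{2/3}\geqslant(1-C\ep_0)\Phi(\ep_0).
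\]
As \(\Phi\leqslant I^{2/3}\alpha^{1/3}\leqslant C\), this bounds \(\int\vartheta P\,d\ep\). The same integration of \eqref{eq:Phi} then bounds \(\int\vartheta G\,d\ep\).
\end{proof}

\begin{lemma}\label{lem:holder}
For \(\delta^{5/4}\leqslant t\leqslant t_*\), we have \(tY/X\leqslant Ct^{1/70}\) and, for some \(\beta>0\),
\[
L\geqslant c,\qquad D^2h\geqslant c,\qquad\norm L_{C^\beta(S^2)}+\norm h_{C^{2,\beta}(S^2)}\leqslant C.
\]
On \(S^2\times[\ep_0,\ep_*]\), the norms \(\norm Y_{L^2}\) and \(\norm L_{W^{2,12/7}}\) are bounded.
\end{lemma}

\begin{proof}
Proposition~\ref{prop:energy} bounds the integral of \(\vartheta f^{5/3}q^{-1/2}\) over \(\Omega\). Let \(a=tf(y_0)\), where \(q(y_0)=t\). In the coordinates of Lemma~\ref{lem:interior}, \(tf=4\det(-D^2\hat q)\) is bounded in \(C^1\). So \(tf\geqslant a/2\) on a set of volume \(ct^2a^3\), and
\[
\vartheta\,a^{14/3}t^{-1/6}\leqslant C.
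\]
In the stated range \(\vartheta\geqslant ct^{1/10}\), so \(tf\leqslant Ct^{1/70}\). By \eqref{eq:S}, the same holds for \(tY/X\). Hence \(\log X\) and \(\log S\) are bounded, and vary by at most \(Ct^{1/70}\) on \([\delta^{5/4},t]\).

The maps in Lemma~\ref{lem:interior} are bounded and have determinant \(t^2\). So the derivatives of \(X\) and \(S\) on level \(t\) are \(O(t^{-m})\), for some fixed \(m\). To compare two points of \(S^2\) at a small distance \(d\), use this bound directly if \(t\geqslant d^{1/(2m)}\), and otherwise pass to the level \(d^{1/(2m)}\). We see that \(X\) and \(S\) are uniformly H\"older continuous. The bounds on \(h\) follow from \([h,h]=S\) and \cite{Ca2}.

On \(S^2\times[\ep_0,\ep_*]\), the form \(\Gamma\) is now uniformly elliptic. So \(f^{1/3}\) is bounded in \(W^{1,2}\subset L^6\), and \(Y\) is bounded in \(L^2\). As \(\ep^2f\leqslant C\), we have \(\ep\abs{f_\ep}\leqslant Cf^{1/6}\abs{(f^{1/3})_\ep}\), so \(\ep Y_\ep\) is bounded in \(L^{12/7}\). This bounds \(L_{\ep\ep}\) in \(L^{12/7}\). The second derivatives of \(L\) along \(S^2\) are bounded by applying elliptic estimates to \eqref{eq:hL} on each level.
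\end{proof}

\begin{lemma}\label{lem:layer}
We have \(D^2h_0\leqslant C\) and \(\norm{h_0-h_\delta}_{C^1}=o(\ep_0)\).
\end{lemma}

\begin{proof}
By \eqref{eq:jump}, \(Y_0\leqslant C/\delta\). Restrict \(h_0\) and \(L_0\) to an affine tangent plane of \(S^2\), and put \(u(z)=\delta^{-1}h_0(\ep_0z)\) and \(l(z)=L_0(\ep_0z)\). Then
\[
l=(\det D^2u)^{-1/4}\leqslant C,\qquad0\leqslant u^{ij}l_{ij}\leqslant Cl^4.
\]
Since \(h_0-h_\delta=O(\delta)\), we may subtract an affine function so that \(\{u<0\}\) lies between two fixed balls about \(0\), with \(u(0)\leqslant-1\) and \(\nabla u\) bounded.

We use the determinant estimate of Trudinger and Wang \cite{TW1}. At the minimum of \(\log l-\log\abs u-A\abs{\nabla u}^2\) on \(\{u<0\}\), we have
\[
0\leqslant Cl^3+\frac2{\abs u}-2A\Delta u+12A^2u_iu_ju_{ij}.
\]
Choose \(A\) with \(12A\abs{\nabla u}^2\leqslant1\). Then \(2l^{-2}\leqslant\Delta u\leqslant C/\abs u\) at this point, so \(l\geqslant c\abs u\) throughout. Now \cite{CG,Ca2} bound \(D^2u(0)\), as before.

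By Lemma~\ref{lem:holder}, \(h_0-h_\delta=\int_0^\delta L\,dt=\delta L_\delta+o(\delta)\). This function has bounded Hessian, and its oscillation on discs of radius \(\ep_0\) is \(o(\delta)\). So its gradient is \(o(\ep_0)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mink}]
We first remove the correction. Lemmas \ref{lem:noether}, \ref{lem:Zsmall} and \ref{lem:layer} give
\[
\int h_0\zeta\,(Y_0-Y_\delta)=\ep_0v(\ep_0)\Div Z+o(\delta).
\]
The definitions of \(Z\) and \(\lambda\) give
\[
\lambda\int h_0\zeta\,\sigma_\delta=\lambda\Lambda\abs{Q_1}^2+v(\ep_0)\Div Z.
\]
Comparing with \eqref{eq:jump}, we see that the non-negative quantity \(\int h_0\zeta(e^\zeta-1)Y_\delta\) is \(o(\delta)\). By the Cauchy-Schwarz inequality, \(\int\abs{e^\zeta-1}Y_\delta=o(\ep_0)\). Along a sequence \(\delta\to0\), the domains converge in \(\cK_R\), the numbers \(\lambda\) converge to some \(\lambda_*>0\), and \((Y_0-Y_\delta)/\ep_0\) converges weakly to \(\lambda_*\sigma\).

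For \(\chi\in C^\infty(S^2)\), put \(j=\int\chi Y\). By \eqref{eq:hL} and Lemma~\ref{lem:boundary},
\[
j(0)-j(\ep_0)+\ep_0j'(\ep_0)=6\int(h_0-h_\delta)[\chi,L_\delta]+6\int(L_0-L_\delta)[h_0,\chi].
\]
The trace theorem bounds \(L_\delta\) in \(W^{1,1}(S^2)\), and \(\int\abs{L_0-L_\delta}\leqslant C\delta\). So the right-hand side is \(o(\ep_0)\), by Lemma~\ref{lem:layer}. Thus \(j'(\ep_0)\to-\lambda_*\int\chi\,d\sigma\). Equation \eqref{eq:Y} gives
\[
\abs{j''}\leqslant C\int\bigl(1+\abs{\nabla_{S^2}L}^2+Y\bigr),
\]
which is bounded in \(L^2(\ep_0,\ep_*)\), because \(W^{2,12/7}\subset W^{1,4}\). Hence the limit domain has \(j'(0+)=-\lambda_*\int\chi\,d\sigma\). This is \eqref{eq:weak} for \(\lambda_*\sigma\). Dilating \(\Omega\) by a factor \(\kappa\) multiplies \(Y_\ep\) by \(\kappa^{-1/4}\), so we may arrange \(\lambda_*=1\).

The estimates of Lemma~\ref{lem:holder} hold in the limit for all small \(t>0\). Its proof shows that \(L\), \(D^2h\) and \(h_{\ep\ep}=-L(2+tY/X)\) are H\"older continuous in \((\omega,\ep)\). As \(h_\ep\) and \(L_\ep\) have zero trace on \(\ep=0\), the even extensions have the stated regularity.
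\end{proof}

\section{The special orbits}\label{sec:smooth}

Suppose the \(\U_a\) span \(\bR^3\) and sum to zero. We apply Theorem~\ref{thm:mink} to the measure with mass \(m_a=3\sqrt6\,\abs{\U_a}\) at \(\omega_a=\U_a/\abs{\U_a}\). Put \(\cA=\partial_\ep^2+3L^5[h,\cdot\,]\). On the cylinder, \eqref{eq:S}, \eqref{eq:hL} and \eqref{eq:weak} become the elliptic equations
\begin{gather}
3[h,h]+2L^{-5}h_{\ep\ep}+L^{-4}=0,\label{eq:a}\\
\cA L=L^5Y(1+\tfrac54e),\qquad e=-2-h_{\ep\ep}/L,\label{eq:b}\\
\cA^*Y=12[L,L]-2\sum_am_a\delta_{(\omega_a,0)}.\label{eq:c}
\end{gather}
Let \(\rho\) be the distance to \((\omega_a,0)\). We write \(O^*(\rho^b)\) for a term whose \(j\)th derivatives are \(O(\rho^{b-j-\kappa})\), for all \(j\geqslant0\) and all \(\kappa>0\).

\begin{lemma}\label{lem:regular}
Away from the points \((\omega_a,0)\), the functions \(h,L,Y\) are smooth and \(Y>0\). Near \((\omega_a,0)\), the quantities \(L\) and \(D^2h\) are constant up to \(O^*(\rho)\), and \(Y=Y^a+O^*(1)\). Here \(Y^a>0\) is homogeneous of degree \(-1\) and solves \(\cA_aY^a=-2m_a\delta_{(\omega_a,0)}\), where \(\cA_a\) is the principal part of \(\cA\) at this point.
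\end{lemma}

\begin{proof}
Equation \eqref{eq:b} gives \(L\in W^{2,2}\), so the right-hand side of \eqref{eq:c} is a finite measure. By duality with the \(W^{2,p}\) estimates for \(\cA\), we get \(Y\in L^p\) for all \(p<3\). Then \(L\in W^{2,p}\) for \(p<3\), and \eqref{eq:a} gives \(h\in W^{3,p}\) for all finite \(p\).

Away from the special points, \([L,L]\in L^p\) for \(p<3/2\) now gives \(Y\in L^p\) for all finite \(p\). We get in turn \(L\in W^{2,p}\), \(h\in C^{3,\beta}\) and \(Y\in W^{1,p}\). Schauder theory then gives smoothness. The inequality \eqref{eq:super} extends across \(\ep=0\), so \(Y>0\).

Near \((\omega_a,0)\), let \(h^a\) be the second order Taylor polynomial of \(h\). Rescale an annulus of radius \(d\) to unit size, and consider
\[
d^{\kappa-3}(h-h^a),\qquad d^{\kappa-1}\bigl(L-L(\omega_a,0)\bigr),\qquad d^{\kappa+1}Y.
\]
By the first paragraph, these are bounded in \(C^{2,\beta}\), \(C^\beta\) and \(L^p\), \(p<3\), respectively. They satisfy rescaled equations with uniformly controlled coefficients, the quadratic term in \eqref{eq:c} acquiring a factor \(d^{1-\kappa}\). The same iteration thus bounds all their derivatives. This proves the statements for \(L\) and \(D^2h\), and gives \(Y=O^*(\rho^{-1})\). Now \eqref{eq:c} shows that the distribution \(\cA_a(Y-Y^a)\) is a function of size \(O^*(\rho^{-2})\). So \(Y-Y^a=O^*(1)\).
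\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only existence remains. In our variables, \eqref{eq:coords} reads
\begin{equation}\label{eq:V}
\begin{gathered}
\nu=\frac{r^3\omega}{3L},\qquad\mu=\frac{r^4\ep}{\sqrt6},\\
r^2V=L^{-1}\Pi^T(D^2h)^{-1}\Pi+\tfrac14L^2Y\,\omega\omega^T,
\end{gathered}
\end{equation}
where \(\Pi=1-L^{-1}\nabla L\,\omega^T\) projects \(\bR^3\) to \(\omega^\perp\). The ratio \(\mu/\abs\nu^{4/3}\) is a constant multiple of \(\ep L^{4/3}\). This has positive \(\ep\)-derivative and tends to \(\pm\infty\) as \(\ep\to\pm\sqrt{t_{\max}}\). So the double of \(\overline\Omega\) is identified with \(\Sigma\). By Lemma~\ref{lem:regular}, \(V\) is smooth and positive definite on the complement of the closed rays \(\bR_{\geqslant0}\U_a\) in \(\bR^4\). The identities of Proposition~\ref{prop:cone} extend across \(\mu=0\) by continuity.

Take linear coordinates in which the \(a\)th ray is the \(\nu_3\)-axis. On \(\nu_3=1\), Lemma~\ref{lem:regular} and \eqref{eq:V} give
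\begin{equation}\label{eq:model}
V=\begin{pmatrix}A+O^*(\rho)&O^*(1)\\O^*(1)&H+O^*(1)\end{pmatrix},
\end{equation}
where \(A\) is a constant positive \(2\times2\) matrix and \(H>0\) is homogeneous of degree \(-1\) in \((\nu_1,\nu_2,\mu)\). By homogeneity, \(\nu_3\)-derivatives do not worsen these orders. Hence, on this slice, \(\Theta\) differs by \(O^*(\rho^{-1})\) from the form \eqref{eq:curv} for the \(\nu_3\)-independent matrix \(\diag(A,H)\).

For orthonormal coordinates, with \(r\), \(L\) and \(D^2h\) evaluated on the ray, we have
\begin{gather*}
H=\tfrac14r^{-2}L^2Y^a,\qquad\partial_\mu^2+\sum A_{ij}\partial_{\nu_i}\partial_{\nu_j}=6r^{-8}\cA_a,\\
d\nu_1\,d\nu_2\,d\mu=\frac{r^{10}\,d\omega\,d\ep}{9\sqrt6\,L^2}.
\end{gather*}
So the leading part of \(\Theta\) is a Dirac monopole, with period \(\pm m_a\omega_a/(3\sqrt6)=\pm\U_a\). Thus \(\Theta\) descends to a closed form with integral periods on \(\Sigma\) minus \(n\) points. It is the curvature of a connection \(\theta\) on a principal \(T^3\)-bundle. On the pull-back of this bundle, \eqref{eq:ansatz} is a torsion-free \(G_2\)-structure, homogeneous of degree three.

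To extend over the \(a\)th ray, change the integral basis so that \(\U_a=e_3\). This is where primitivity is used. The matrix \(\diag(A,H)\), with its Dirac connection, is the Gibbons-Hawking description of a flat \(G_2\)-structure \(\varphi_0\) on \(T^2\times\bR\times\bC^2\). Here \((\nu_1,\nu_2,\mu)\) are quadratic functions of \(z\in\bC^2\). Radial integration in the slice gives a gauge in which \(\theta\) differs from the model connection by a one-form with coefficients \(O^*(1)\). We use this gauge to attach \(T^2\times\{z=0\}\) to the slice, and extend by homogeneity.

Measured in the flat metric, \(d\nu_1\), \(d\nu_2\) and \(d\mu\) are \(O(\abs z)\), while \(\theta_3=O(\abs z^{-1})\) and \(H=O(\abs z^{-2})\). Substituting \eqref{eq:model} in \eqref{eq:ansatz} gives \(\varphi=\varphi_0+O^*(\abs z)\) along \(\nu_3=1\), with derivatives now taken in \(z\). So \(\varphi\) extends as a \(G_2\)-structure of class \(W^{1,p}\), for every finite \(p\).

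The metric is Ricci-flat away from a submanifold of codimension four, which has zero capacity. In harmonic coordinates it is therefore a weak solution of the elliptic Einstein system everywhere, and so is smooth, cf.\ DeTurck and Kazdan \cite{DK}. The form \(\varphi\) is weakly parallel, and hence smooth too. The torus acts by isometries and \(E\) generates homotheties, so both actions are smooth. As \(g(E,\cdot)=r\,dr\) and \(r^2=g(E,E)\), the seven-manifold is the Riemannian cone over the smooth compact hypersurface \(M=\{r=1\}\). This is toric nearly K\"ahler, and its graph is the given one.
\end{proof}

\section{Examples}\label{sec:examples}

The topology of \(M\) can be read off from the graph.

\begin{corollary}
If the \(\U_a\) generate \(\bZ^3\), then \(M\) is diffeomorphic to the connected sum
\[
(n-4)(S^2\times S^4)\mathbin{\#}(n-3)(S^3\times S^3).
\]
For each \(n\geqslant5\), this manifold carries infinitely many non-homothetic nearly K\"ahler metrics. Their cones have holonomy equal to \(G_2\).
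\end{corollary}

\begin{proof}
By \eqref{eq:homotopy}, \(M\) is simply connected with \(H_2(M,\bZ)=\bZ^{n-4}\). It is spin and has torsion-free homology. The torus action has no fixed points and lifts to every line bundle \cite{LMS}. By localisation, the Euler characteristic, the cubic form and \(p_1\) all vanish. Wall's classification \cite{Wall} identifies \(M\). As \(M\) is not a sphere, the cone has holonomy \(G_2\) \cite{Bar}.

Isometries thus preserve \(\varphi\) up to sign. No four-torus is multi-Hamiltonian for both \(\varphi\) and \({*}\varphi\) \cite[Section 2]{MS}, so \(T^3\) is a maximal torus of the isometry group. The metric therefore determines the graph up to \(\mathrm{GL}(3,\bZ)\). Now take \(e_1,e_2,e_3\), the vectors \((b_j,1,0)\) for \(0<b_1<\dots<b_{n-4}\), and minus their sum. The determinants of triples are unbounded, so there are infinitely many inequivalent graphs.
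\end{proof}

\begin{example}[Lines]
Any finite collection of rational lines through the origin that spans \(\bR^3\) is the graph of a \(G_2\)-cone. The three coordinate axes give a nearly K\"ahler structure on \(2(S^2\times S^4)\mathbin{\#}3(S^3\times S^3)\).
\end{example}

\begin{example}[Lifted graphs]
In a finite graph in \(\bR^3\) with zero tension at each vertex, the primitive directions of the unbounded edges sum to zero. If they are distinct and span \(\bR^3\), then the rays in these directions form the graph of a \(G_2\)-cone. This applies to the lifted graphs of \cite{DMS}. For their space \(M_{m,n}\), the directions are
\[
(-1,-1,0),\quad(-1,1,n),\quad(1,-1,m),\quad(1,1,-m-n).
\]
By \eqref{eq:homotopy}, the link has fundamental group of order \(2(m+n)\). This agrees with the asymptotic cone over \((S^3\times S^3)/\bZ_{2(m+n)}\) found in \cite{FHN2}. Graphs with five or more such ends give links that are not covered by \(S^3\times S^3\).
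\end{example}

\end{document}
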